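\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,enumerate}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\db}{\overline\partial}
\newcommand{\re}{\operatorname{Re}}
\title{A Skoda-type division theorem for arbitrary ideals and local division on convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $f$ be an arbitrary matrix of functions holomorphic near a compact set $K$ of $\cc^n$. We attach to a holomorphic map $g$ a pointwise quantity, computed by linear algebra from finitely many derivatives of $f$ and $g$, which is locally in $L^q$ if and only if $fh=g$ is locally solvable. We prove that it controls a holomorphic solution $h$ in $L^q(D,e^{-\varphi})$, $q\in(0,2]$, for every pseudoconvex domain $D\subset K$ and every plurisubharmonic weight $\varphi$, with a constant independent of $D$ and $\varphi$. When $D$ is any bounded convex domain and $f$ is polynomial, we prove that an $L^q$ solution exists if and only if the size of the local solutions is in $L^q$. We also show that $L^2$ division is not a local property on general pseudoconvex domains.
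\end{abstract}
\maketitle

\section{Introduction}
This article deals with the following division problem. Given a domain $D$ of $\cc^n$, an $r\times m$ matrix $f$ of holomorphic functions and a holomorphic map $g:D\to\cc^r$, we want to read from $g$ whether the equation
\begin{equation}\label{div}
fh=g
\end{equation}
has a holomorphic solution $h:D\to\cc^m$ of prescribed growth. For $r=1$ this is the equation $g=f_1h_1+\dots+f_mh_m$.

When the $f_i$ are bounded and $|f|\geq\delta>0$, the search for bounded solutions is the corona problem. Carleson \cite{Car} solved it in the disc, and counterexamples in the ball and the polydisc are given in the recent preprint \cite{PWY}. Solutions in Hardy spaces do exist on strictly pseudoconvex domains \cite{Am,AC}.

When the generators have common zeros, there are two classical $L^2$ theories. Skoda's theorem \cite{Sk} holds on every pseudoconvex domain and for every plurisubharmonic weight. However, like its refinements \cite{Va,Ta}, it only involves $|g|$, so it cannot distinguish an ideal from its integral closure. In general it does not even apply to $g=f_1$. The theory of Ehrenpreis, Malgrange and Palamodov, in the form given by H\"ormander \cite[Chapter VII]{Ho1}, applies to every element of a polynomial module, but it requires a slowly varying weight.

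Alexandre and Mazzilli \cite{AM} pointed out this defect of Skoda's condition and asked for conditions as close as possible to being necessary and sufficient. They found such conditions for $L^q$ and $BMO$ solutions on a strictly convex domain of $\cc^2$, for two generators holomorphic near $\overline D$ whose zero sets are transverse to the boundary and form a complete intersection. More recently, uniform division estimates for polynomial ideals have entered the proofs of the Arveson--Douglas conjecture by Bruce and Dor-On \cite{BD} and by Ding, Fang and Tang \cite{DFT1,DFT2}, in the settings of the Fock space, the projective space and the ball.

\medskip
Our main result has the generality of Skoda's theorem as to domains and weights, and it sees the whole ideal. Let $J_k=\cc[w_1,\dots,w_n]/(w)^{k+1}$, with the Hermitian norm for which the monomials are orthonormal, and set
$$j^ku(z)=\sum_{|\alpha|\leq k}\frac{1}{\alpha!}\frac{\partial^{\alpha}u}{\partial z^\alpha}(z)\,w^\alpha\in J_k .$$
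Let $F_k(z):J_k^m\to J_k^r$ be the multiplication by $j^kf(z)$. For $G:D\to J_k^r$ we put
$$|G|_f(z)=\min\{|H|,\ H\in J_k^m,\ F_k(z)H=G(z)\},$$
with the value $+\infty$ if there is no such $H$. Thus $|j^kg|_f(z)$ is the cost of solving (\ref{div}) to order $k$ at the single point $z$. When $r=1$ and $f(z)\neq0$ we have $|G|_f^2=\langle(F_kF_k^*)^{-1}G,G\rangle$, and $|j^0g|_f=|g|/|f|$. Plurisubharmonic functions are always assumed not to be identically $-\infty$, and integrals are taken with respect to Lebesgue measure.

\begin{theorem}\label{main}
Let $f$ be an $r\times m$ matrix holomorphic in a neighborhood of a compact set $K\subset\cc^n$ and let $q\in(0,2]$. There exist an integer $k$ and a constant $C$, depending only on $f$, $K$ and $q$, with the following property. Let $D\subset K$ be a pseudoconvex domain, $\varphi$ a plurisubharmonic function on $D$ and $g:D\to\cc^r$ a holomorphic map. Let $G=j^kg$, or more generally let $G:D\to J_k^r$ be any holomorphic map with constant term $g$. Then there is a holomorphic solution $h$ of (\ref{div}) such that
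\begin{equation}\label{est}
\int_D|h|^qe^{-\varphi}\leq C\int_D|G|_f^q\,e^{-\varphi},
\end{equation}
provided the right-hand side is finite.

If $f$ is polynomial, the same holds for all pseudoconvex domains of $\cc^n$, with a factor $(1+|z|^2)^{-M}$ in the left-hand integral and with $k,C,M$ depending only on $f$ and $q$.
\end{theorem}

Nothing is assumed on the boundary of $D$, on the singularities of $\varphi$, or on the zeros of $f$, which may be non-reduced and have embedded components. The following corollary shows how close the hypothesis is to being necessary.

\begin{corollary}\label{cor}
Let $f,K,q,k,D,\varphi$ and $g$ be as in the first part of Theorem \ref{main}.
\begin{enumerate}[(i)]
\item The function $|j^kg|_f$ is in $L^q$ near a point of $D$ if and only if (\ref{div}) has a holomorphic solution near this point.
\item Equation (\ref{div}) has a holomorphic solution in $L^q(e^{-\varphi})$ if and only if $g$ is the constant term of a holomorphic $G:D\to J_k^r$ with $|G|_f\in L^q(e^{-\varphi})$.
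\item If $g=f\gamma$ with $\gamma$ of class $C^k$ on $D$, and if $\partial^\alpha\gamma/\partial z^\alpha\in L^q(e^{-\varphi})$ for $|\alpha|\leq k$, then (\ref{div}) has a holomorphic solution in $L^q(e^{-\varphi})$.
\end{enumerate}
\end{corollary}

Point (iii) turns smooth solutions into holomorphic ones, as does \cite[Theorem 1.1]{AM}, but it holds on every bounded pseudoconvex domain. It uses the holomorphic derivatives of $\gamma$ where \cite{AM} uses the antiholomorphic ones. Theorem \ref{counter} below shows that the latter would not suffice.

\medskip
The choice $G=j^kg$ costs derivatives near the boundary. On convex domains we can give a condition on $g$ alone which loses nothing. For $D$ bounded and convex and $z\in D$, we define a norm on $\cc^n$ and its balls by
$$\|v\|_z=\inf\{t>0,\ z+\lambda v/t\in D\text{ for all }|\lambda|\leq1\},\qquad B(z,\rho)=\{\zeta,\ \|\zeta-z\|_z<\rho\}.$$
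On a strictly convex domain these are comparable to the Koranyi balls used in \cite{AM}. We fix $\kappa\in(0,\frac12]$ and set
$$N_g(z)=\inf\Big\{\sup_{B(z,\kappa)}|h|,\ h\text{ holomorphic and }fh=g\text{ on }B(z,\kappa)\Big\}\in[0,+\infty].$$

\begin{theorem}\label{convex}
Let $D$ be a bounded convex domain of $\cc^n$, $f$ an $r\times m$ matrix of polynomials of degree at most $d$, and $g:D\to\cc^r$ a holomorphic map.
\begin{enumerate}[(i)]
\item If $\varphi$ is plurisubharmonic and $N_g\in L^2(e^{-\varphi})$, there is a holomorphic solution of (\ref{div}) such that $\int_D|h|^2e^{-\varphi}\leq C\int_DN_g^2e^{-\varphi}$.
\item For $q\in(0,2]$, equation (\ref{div}) has a holomorphic solution in $L^q(D)$ if and only if $N_g\in L^q(D)$. The least $L^q$ norm of a solution lies between $C^{-1}\|N_g\|_{L^q}$ and $C\|N_g\|_{L^q}$.
\end{enumerate}
The constant $C$ depends only on $n,m,d,\kappa$ and $q$.
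\end{theorem}

No smoothness, finite type, transversality or complete intersection is assumed, and $C$ depends neither on $D$ nor on the coefficients of $f$. On the other hand, we have not proved Theorem \ref{convex} for $q>2$ or for transcendental generators, two cases which \cite{AM} covers in its two-dimensional setting.

Taking $\kappa$ small, we will see that on a convex domain $L^q$ solvability near each point of $\overline D$ implies global $L^q$ solvability. This fails on pseudoconvex domains, even for linear generators.

\begin{theorem}\label{counter}
There exist a bounded pseudoconvex domain $D\subset\cc^4$, open sets $U_1,U_2$ covering $\cc^4$ and a holomorphic function $g$ on $D$ such that
\begin{enumerate}[(i)]
\item $g/z_l$ is holomorphic on $D$ and belongs to $L^2(D\cap U_l)$ for $l=1,2$;
\item $g=z_1\gamma_1+z_2\gamma_2$ with $\gamma_l$ smooth and $\partial^\alpha\gamma_l/\partial\overline z^\alpha\in L^2(D)$ for all $\alpha$;
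\item $g=z_1h_1+z_2h_2$ has no holomorphic solution in $L^2(D)$.
\end{enumerate}
\end{theorem}

To prove Theorem \ref{main}, we show that along a dense open part of any analytic set, $f$ has an approximate generalized inverse which is a differential operator. Skoda's theorem lets us absorb the poles of this operator, and we conclude by induction on the dimension of the analytic set. The operators are in the spirit of the Noetherian operators of Ehrenpreis and Palamodov, and induction over strata is classical in the division of smooth functions \cite{Mal}.

The proof of Theorem \ref{convex} is a descent along a resolution by finite-dimensional spaces of polynomial relations, normed by their size on small balls. This scheme is used in \cite{DFT1,DFT2}; in \cite{DFT1} the curvature of these norms is absorbed by a large power of a positive line bundle. The new point is Proposition \ref{flat}: on a convex domain no additional positivity is needed.

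The paper is organized as follows. Section \ref{tools} collects the tools. In Section \ref{operators} we construct the operators, and in Section \ref{proof} we prove Theorem \ref{main} and Corollary \ref{cor}. Theorems \ref{convex} and \ref{counter} are proved in Section \ref{local}.

\section{Notations and tools}\label{tools}
\subsection{Jets}
For $k\geq j$ we denote by $\pi$ the truncation $J_k\to J_j$, so that $\pi F_k=F_j\pi$. If $G$ is continuous, then $|G|_f$ is lower semicontinuous.

Let $L$ be a differential operator of order at most $k-j$ with holomorphic matrix coefficients. By Leibniz' rule there is a holomorphic matrix $L^{[j]}$ such that $j^j(Lu)=L^{[j]}j^ku$ for all $u$. Its entries are linear combinations of the derivatives of order at most $j$ of the coefficients of $L$.

\subsection{Two $L^2$ theorems}
We use Skoda's theorem in the following weakened form, see \cite{Sk} or \cite[VIII.9]{De2}.

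\begin{theorem}\label{skoda}
Let $D\subset\cc^n$ be a pseudoconvex domain, $\Phi$ a plurisubharmonic function and $v:D\to\cc^s$ a holomorphic map, $v\not\equiv0$. Every holomorphic function $b$ for which the right-hand side below is finite can be written $b=\sum v_ia_i$, with $a=(a_1,\dots,a_s)$ holomorphic and
$$\int_D|a|^2|v|^{-2(n+1)}e^{-\Phi}\leq(n+1)\int_D|b|^2|v|^{-2(n+2)}e^{-\Phi}.$$
\end{theorem}

The next statement is the H\"ormander--Demailly theorem \cite{De1} for $(n,l)$-forms, which we identify with $(0,l)$-forms.

\begin{theorem}\label{HD}
Let $D\subset\cc^n$ be pseudoconvex, $\omega$ a K\"ahler form on $D$ and $\Phi$ a plurisubharmonic function with $i\partial\db\Phi\geq t\omega$, $t>0$. If $\beta$ is a $\db$-closed $(0,l)$-form, $l\geq1$, with $|\beta|_\omega\in L^2(e^{-\Phi})$, there is $u$ such that $\db u=\beta$ and $\int_D|u|_\omega^2e^{-\Phi}\leq t^{-1}\int_D|\beta|^2_\omega e^{-\Phi}$.
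\end{theorem}

\subsection{Balls in a convex domain}\label{balls}
In this subsection $D$ is bounded and convex. The facts below are standard, see for example \cite{Zi}. We recall the proofs in order to see that the constants in $\lesssim$ and $\eqsim$ depend only on $n$.

\begin{lemma}\label{geom}
Let $a\in D$.
\begin{enumerate}[(i)]
\item For $z\in D$ we have $\|v\|_a\leq(1+\|z-a\|_a)\|v\|_z$. If $\|z-a\|_a<1$, we also have $\|v\|_z\leq(1-\|z-a\|_a)^{-1}\|v\|_a$.
\item There are affine coordinates $w^a_1,\dots,w^a_n$ such that $\re w^a_i<1$ on $D$ and $\max_i|w^a_i(z)|\leq\|z-a\|_a\leq\sum_i|w^a_i(z)|$.
\item Let $\psi$ be the logarithm of the Bergman kernel on the diagonal and $\omega=i\partial\db\psi$. Then $|v|_\omega\eqsim\|v\|_a$ at the point $a$, and $|\partial\psi|_\omega\lesssim1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For $t>\|z-a\|_a$, the point $z'=a-(z-a)/t$ is in $D$ and $a=(z+tz')/(1+t)$. By convexity, $z+\lambda v\in D$ implies $a+\lambda v/(1+t)\in D$, which gives the first inequality. The second follows from $B(a,1)\subset D$.

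(ii) Let $\Lambda$ be the compact set of the linear forms $\xi$ with $\re\xi(z-a)\leq1$ on $D$. By the Hahn--Banach theorem, $\|v\|_a=\max_{\xi\in\Lambda}|\xi(v)|$. Choose $\xi_1,\dots,\xi_n\in\Lambda$ with determinant of maximal modulus. By Cramer's rule, each $\xi\in\Lambda$ is a combination of the $\xi_i$ with coefficients of modulus at most $1$. We take $w^a_i=\xi_i(z-a)$.

(iii) The statement is affinely invariant, so we use the coordinates $w=w^a$, in which $\{\sum|w_i|<1\}\subset D\subset\{\re w_i<1\text{ for all }i\}$. By the first inclusion and Cauchy's inequalities, the Bergman kernel and its derivatives are bounded at $0$. By the second, the functions
\begin{equation}\label{ka}
k_a=\prod_{i=1}^n(2-w^a_i)^{-3}
\end{equation}
and $w_ik_a$ have bounded $L^2$ norms. The extremal definitions of the kernel and of the metric then bound both from below at $0$.
\end{proof}

By (i) the norms $\|\cdot\|_z$ vary continuously, so $N_g$ is lower semicontinuous by Montel's theorem. They also form a slowly varying metric in the sense of \cite[Section 1.4]{Ho2}. Hence, by \cite[Theorem 1.4.10]{Ho2}, for $\varepsilon\in(0,\frac12]$ there is a locally finite covering of $D$ by balls $B(a,\varepsilon)$, $a\in A$, with bounded overlap, and a subordinate partition of unity $(\chi_a)_{a\in A}$ with $|d\chi_a|_\omega$ bounded. The bounds depend only on $n$ and $\varepsilon$. We call this an $\varepsilon$-partition.

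\section{Construction of the operators}\label{operators}
We treat the two parts of Theorem \ref{main} together.

In the \emph{polynomial case} we set $X=K=\cc^n$ and $R=\cc[z]$. A subvariety is an algebraic subset of $X$.

In the \emph{analytic case}, $f$ is holomorphic on an open set $U\supset K$. Only finitely many components of $U$ meet $K$, and $D$ lies in one of them, so we may assume that $U$ is connected. Let $X$ be the envelope of holomorphy of $U$ and $R=\oo(X)$. Then $X$ is a Stein manifold containing $U$, the functions $z_1,\dots,z_n$ are local coordinates at each of its points, and $f$ extends to $X$. A subvariety is a closed analytic subset of $X$ with finitely many irreducible components.

In both cases $\mathcal I_Z$ denotes the ideal sheaf of a subvariety $Z$.

\begin{proposition}\label{inverse}
Let $Z\neq\emptyset$ be a subvariety of $X$, possibly $X$ itself, and let $j\geq0$, $N\geq1$. There exist $k\geq j$, a function $p\in R$ which vanishes identically on no component of $Z$, and matrices $L:J_k^r\to J_j^m$ and $E:J_k^m\to J_j^m$ with entries in $R$, those of $E$ being sections of $\mathcal I_Z^N$, such that
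\begin{equation}\label{id}
pF_j\pi=F_jLF_k+F_jE .
\end{equation}
\end{proposition}

We first prove a local version, for differential operators.

\begin{lemma}\label{germ}
Let $y$ be a regular point of $Z$, $\oo$ the ring of germs at $y$, $I=\mathcal I_{Z,y}$ and $\nu\geq1$. There exist $p\in\oo\setminus I$ and matrix differential operators $L$ and $E$, with coefficients in $\oo$ and in $I^\nu$ respectively, such that
$$pfh=fL(fh)+fE(h)\qquad\text{for all }h\in\oo^m .$$
\end{lemma}

\begin{proof}
Choose coordinates $(x,t)$ centered at $y$ in which $Z=\{t=0\}$; either group of variables may be empty. Let $\mathcal N=f\oo^m$. By the Artin--Rees lemma there is $l\geq1$ such that $\mathcal N\cap I^l\oo^r\subset I^\nu\mathcal N$.

The quotient $\oo/I^l$ is a free $\cc\{x\}$-module with basis $(t^\alpha)_{|\alpha|<l}$, and $f$ induces a $\cc\{x\}$-linear map $\Phi:(\oo/I^l)^m\to(\oo/I^l)^r$. Over the field of fractions of $\cc\{x\}$, the map $\Phi$ has a generalized inverse. Clearing denominators, we get $p\in\cc\{x\}\setminus\{0\}$ and a $\cc\{x\}$-linear map $\Psi$ such that $\Phi\Psi\Phi=p\Phi$.

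By Taylor's formula, the coefficient of $t^\alpha$ in the expansion of $u\in\oo$ is congruent modulo $I^l$ to
$$\frac1{\alpha!}\sum_{|\beta|<l}\frac{(-t)^\beta}{\beta!}\,\partial_t^{\alpha+\beta}u .$$
Hence $\Psi$ is induced by a differential operator $L:\oo^r\to\oo^m$. The differential operator $P(h)=pfh-fL(fh)$ then takes its values in $\mathcal N\cap I^l\oo^r\subset I^\nu\mathcal N$.

Write $P=\sum P_\beta\partial^\beta$. Applying $P$ to monomials, we see by induction on $|\beta|$ that the columns of $P_\beta$ belong to $I^\nu\mathcal N=f(I^\nu\oo^m)$. Thus $P_\beta=fE_\beta$, where $E_\beta$ has its entries in $I^\nu$, and we take $E=\sum E_\beta\partial^\beta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{inverse}]
Choose a regular point of $Z$ on each component and apply Lemma \ref{germ} there with $\nu=N+j$. Take $k$ such that all the operators obtained have order at most $k-j$. Near each of these points, and where $p\neq0$, we have the identity of operators $f=f\circ(p^{-1}L)\circ f+f\circ(p^{-1}E)$. Taking $j$-jets gives
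$$p^{j+1}F_j\pi=F_j\big(p^{j+1}(p^{-1}L)^{[j]}\big)F_k+F_j\big(p^{j+1}(p^{-1}E)^{[j]}\big).$$
The two matrices in parentheses are holomorphic across $\{p=0\}$, and the second one has its entries in $I^N$. So at each chosen point (\ref{id}) has a germ of solution whose first component does not vanish identically on $Z$.

Now (\ref{id}) is a homogeneous linear system in $(p,L,E)$. Its solutions for which the entries of $E$ lie in $\mathcal I_Z^N$ form a coherent sheaf. The stalks of this sheaf are generated by the solutions over $R$. This follows from Cartan's Theorem A in the analytic case, and from the flatness of the rings of germs over $\cc[z]$ in the polynomial case. Hence for each component of $Z$ there is a solution over $R$ with $p\not\equiv0$ on that component. A generic linear combination of these solutions has the required properties.
\end{proof}

\section{Proof of the main result}\label{proof}
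In this section, $a\lesssim b$ means $a\leq C(1+|z|^2)^Mb$ on $D$. Given the datum $G$, we say that a measurable function $\theta\geq0$ is \emph{admissible} if
$$\int_D\theta^q(1+|z|^2)^{-M}e^{-\varphi}\leq C\int_D|G|_f^q\,e^{-\varphi}<\infty .$$
In both definitions $C$ and $M$ may change from line to line, but they do not depend on $D$, $\varphi$ or $G$. In the analytic case $z$ is bounded and $M$ plays no role. Sums of admissible functions are admissible, and $|u|\lesssim1$ for every fixed $u\in R$.

We begin with an $L^q$ form of Skoda's theorem. Reaching exponents $q<2$ through the weight is a well-known device, see \cite{BP}.

\begin{lemma}\label{Lq}
Let $v\in R^s$ be fixed, $v\not\equiv0$, and let $\mu=2(n+2)/q$. If $b$ is holomorphic on $D$ and $|b|/|v|^\mu$ is admissible, then $b=\sum v_ia_i$ with $a$ holomorphic and $|a|/|v|$ admissible.
\end{lemma}

\begin{proof}
We may assume $b\not\equiv0$. Let $\varphi'=\varphi+M\log(1+|z|^2)$, where $M$ is given by the hypothesis. Theorem \ref{skoda} with $\Phi=\varphi'+(2-q)\log|b|$ gives $a$ such that
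$$\int_D|a|^2|b|^{q-2}|v|^{-2(n+1)}e^{-\varphi'}\leq(n+1)\int_D|b|^q|v|^{-2(n+2)}e^{-\varphi'}.$$
Since $|a|^q\leq|a|^2|b|^{q-2}+|b|^q$ where $b\neq0$, and since $|v|\lesssim1$, we have almost everywhere
$$|a|^q|v|^{-q}\lesssim|a|^2|b|^{q-2}|v|^{-2(n+1)}+|b|^q|v|^{-2(n+2)}.\qedhere$$
\end{proof}

For each subvariety $Z$ we choose $u_1,\dots,u_s\in R$ which vanish on $Z$ and generate $\mathcal I_Z$ at every point of $K$, and we set $d_Z=|u|$. We take $d_\emptyset=1$, and we have $d_X=0$. The next proposition solves the equation up to an error which is flat along $Z$.

\begin{proposition}\label{induction}
Let $Z$ be a subvariety of $X$, $j\geq0$ and $N\geq1$. There is an integer $k^*\geq j$, independent of $D$ and $\varphi$, with the following property. For every holomorphic $G:D\to J_{k^*}^r$ with $|G|_f\in L^q(e^{-\varphi})$, there exist a holomorphic map $H:D\to J_j^m$ and an admissible function $\theta$ such that, almost everywhere,
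$$|H|\leq\theta\qquad\text{and}\qquad|\pi G-F_jH|_f\leq d_Z^N\theta .$$
\end{proposition}

\begin{proof}
We argue by induction on $\dim Z$. If $Z=\emptyset$, we take $k^*=j$, $H=0$ and $\theta=|G|_f$.

Assume $Z\neq\emptyset$ and let $k,p,L,E$ be given by Proposition \ref{inverse}. Then $|E|\lesssim d_Z^N$. We set $v=(p,u_1^N,\dots,u_s^N)$, so that $|v|$ is comparable to $|p|+d_Z^N$. Let $Z'$ be the union of the components of $Z\cap\{p=0\}$ which meet $K$. Then $\dim Z'<\dim Z$, and $Z'=\{v=0\}$ near $K$. By the Nullstellensatz there is $N'$ such that $d_{Z'}^{N'}\lesssim|v|^\mu$.

The induction hypothesis, applied to $(Z',k,N')$, gives $k^*$, a holomorphic map $H_1:D\to J_k^m$ and an admissible $\theta_1\geq|H_1|$ such that $G_1=\pi G-F_kH_1$ satisfies
\begin{equation}\label{G1}
|G_1|\lesssim|G_1|_f\lesssim|v|^\mu\theta_1 .
\end{equation}
Applying Lemma \ref{Lq} to each component of $G_1$, we get holomorphic maps $G_2$ and $G_3=\sum u_i^NG_{3,i}$, and an admissible $\theta_2$, such that
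$$G_1=pG_2+G_3,\qquad|G_2|\leq|v|\theta_2,\qquad|G_3|\leq d_Z^N|v|\theta_2 .$$
We set
$$H=\pi H_1+LG_2,\qquad T=\pi G-F_jH=\pi G_1-F_jLG_2 .$$
The map $H$ is holomorphic and $|H|\lesssim\theta_1+\theta_2$. It remains to estimate $|T|_f$.

At almost every point we can write $G_1=F_k\eta$ with $\eta\in J_k^m$ and $|\eta|=|G_1|_f$. By (\ref{G1}) we have $|\eta|\lesssim|v|\theta_1$. On the one hand, $T=F_j(\pi\eta-LG_2)$, whence
\begin{equation}\label{T1}
|T|_f\lesssim|v|(\theta_1+\theta_2).
\end{equation}
On the other hand, (\ref{id}) gives
$$pT=F_jLF_k\eta+F_jE\eta-F_jL(G_1-G_3)=F_j(E\eta+LG_3),$$
whence
\begin{equation}\label{T2}
|p|\,|T|_f\lesssim d_Z^N|v|(\theta_1+\theta_2).
\end{equation}
We multiply (\ref{T1}) by $d_Z^N$, add (\ref{T2}) and divide by $|p|+d_Z^N$. This yields $|T|_f\lesssim d_Z^N(\theta_1+\theta_2)$ almost everywhere, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
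We apply Proposition \ref{induction} with $Z=X$, $j=0$ and $N=1$, and we take $k=k^*$ and $h=H$. Since $d_X=0$, we have $fh=g$ almost everywhere, hence everywhere. The admissibility of $|h|$ is the required estimate.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $g=f\gamma$ with $\gamma$ of class $C^k$, Leibniz' rule gives $j^kg=F_k\,j^k\gamma$, so $|j^kg|_f\leq|j^k\gamma|$. This proves (iii) and one half of (i). The other half is Theorem \ref{main} on a small ball.

In (ii), sufficiency is Theorem \ref{main}. Conversely, if $h$ is a solution, we regard $h(z)$ as a constant element of $J_k^m$ and set $G=F_kh$. Then $G$ is holomorphic, its constant term is $g$, and $|G|_f\leq|h|$.
\end{proof}

\section{Local division}\label{local}
In the first four subsections $D$ is bounded and convex, and $\psi$, $\omega$ are as in Lemma \ref{geom}. The symbol $\lesssim$ now stands for an inequality up to a constant which does not depend on $D$, $\varphi$, $g$ or the coefficients of $f$.

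\subsection{The $\db$-equation for temperate norms}
Let $E$ be a finite-dimensional vector space. A continuous family $(|\cdot|_z)_{z\in D}$ of norms on $E$ will be called \emph{temperate} if, for some $C_0,N\geq1$,
\begin{equation}\label{temp}
|e|_z\leq C_0(1+\|z-a\|_a)^N|e|_a\qquad\text{for all }a,z\in D,\ e\in E .
\end{equation}
By Lemma \ref{geom}(i), we then have $|\cdot|_z\eqsim|\cdot|_a$ for $z\in B(a,\frac12)$. The norm $|\alpha|$ of an $E$-valued form at $z$ is computed with $\omega$ and $|\cdot|_z$.

\begin{proposition}\label{flat}
Let $E$ carry temperate norms and let $\varphi$ be plurisubharmonic. For every $\db$-closed $E$-valued $(0,l)$-form $\alpha$, $l\geq1$, with $|\alpha|\in L^2(e^{-\varphi})$, there is $u$ such that $\db u=\alpha$ and
$$\int_D|u|^2e^{-\varphi}\leq C\int_D|\alpha|^2e^{-\varphi},$$
where $C$ depends only on $n$, $\dim E$, $C_0$ and $N$.
\end{proposition}

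\begin{proof}
\emph{First case: $E=\cc$ with its usual norm.} This is the Donnelly--Fefferman estimate \cite{DF}, and we follow the argument of \cite{BC}. Let $D'\Subset D$ be convex and $t>0$. By Theorem \ref{HD} there is a solution $u$ on $D'$ of minimal norm in $L^2(e^{-\varphi-t\psi})$. As $\psi$ is bounded on $D'$, the form $ue^{t\psi}$ is orthogonal to $\ker\db$ in $L^2(e^{-\varphi-2t\psi})$. Theorem \ref{HD} for this second weight gives
$$\int_{D'}|u|^2e^{-\varphi}\leq\frac1{2t}\int_{D'}|\alpha+t\,\db\psi\wedge u|^2e^{-\varphi}\leq\frac1t\int_{D'}|\alpha|^2e^{-\varphi}+C_nt\int_{D'}|u|^2e^{-\varphi},$$
where we used $|\partial\psi|_\omega\lesssim1$. We take $t=1/(2C_n)$, let $D'$ exhaust $D$ and pass to a weak limit.

\emph{Second case: $\dim E=1$.} Let $e\neq0$ be in $E$. Since $\re w_i^a<1$ on $D$, we have $\max(1,|w_i^a|)\leq|2-w_i^a|\leq2+|w_i^a|$. Thus
$$s_a=\sum_{i=1}^n\re\,(2-w_i^a)^{1/2}$$
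is a positive pluriharmonic function on $D$, and $s_a(z)\eqsim(1+\|z-a\|_a)^{1/2}$. We set
$$s(z)=\inf_{a\in D}|e|_a^{1/(2N)}s_a(z).$$
Inequality (\ref{temp}) gives $s(z)\gtrsim|e|_z^{1/(2N)}$, and the choice $a=z$ gives the reverse inequality. By Harnack's inequality $s$ is continuous. Hence $-\log s$, which is a supremum of plurisubharmonic functions, is plurisubharmonic. Since $|e|_z^2\eqsim s(z)^{4N}$, it suffices to apply the first case with the weight $\varphi-4N\log s$.

\emph{General case.} We argue by induction on $\dim E$. Let $e\neq0$ and $E'=E/\cc e$. The quotient norms on $E'$ satisfy (\ref{temp}), so we can solve $\db u'=\alpha'$ with estimates, where $\alpha'$ is the image of $\alpha$.

For each $a$, the Hahn--Banach theorem gives a linear right inverse $\sigma_a:E'\to E$ of the projection, of norm at most $2$ for the norms at $a$. Using a $\frac12$-partition, we set $\sigma=\sum\chi_a\sigma_a$. This is a smooth right inverse with $|\sigma|+|\db\sigma|\lesssim1$. The form
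$$\beta=\alpha-\db(\sigma u')=\alpha-\sigma\alpha'-\db\sigma\wedge u'$$
is $\db$-closed, takes its values in $\cc e$, and satisfies $|\beta|\lesssim|\alpha|+|u'|$. The second case gives a solution of $\db u''=\beta$ with estimates, and we take $u=\sigma u'+u''$.
\end{proof}

\subsection{Uniform generation of relations}
The following lemma is a quantitative form of Oka's coherence theorem. Closely related statements are obtained in \cite{DFT1} from the compactness of Quot schemes. We give a direct proof by the methods of Oka and Hermann \cite{He}, using a minor of maximal norm as in \cite{As}.

\begin{lemma}\label{oka}
Given $n,m,d$, there exist $d'$, $c\in(0,1)$ and $C$ with the following property. Let $E$ be a normed space of dimension at most $m$, and $f$ a polynomial of degree at most $d$ on $\cc^n$ whose values are linear maps from $E$ to a finite-dimensional space. Let $B$ be a ball for some norm on $\cc^n$, and $cB$ the concentric ball of radius multiplied by $c$. Let $S$ be the space of $E$-valued polynomials $s$ of degree at most $d'$ such that $fs=0$, normed by $\sup_B|s|$.

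If $\sigma:B\to E$ is holomorphic, $f\sigma=0$ and $|\sigma|\leq1$, then there is a holomorphic map $\tilde\sigma:cB\to S$, bounded by $C$, such that $\tilde\sigma(z)(z)=\sigma(z)$ on $cB$.
\end{lemma}

\begin{proof}
Every norm is equivalent to a Hermitian one, with a constant depending only on the dimension. So we may assume that $E=\cc^m$ and that $B$ is the Euclidean unit ball. We argue by induction on $n$. The cases $n=0$ and $f=0$ are trivial. Below, ``bounded'' means bounded in terms of $n,m,d$.

Let $\varrho$ be the generic rank of $f$. Among the $\varrho\times\varrho$ minors we choose one whose supremum on $B$ is maximal, and we divide all of them by this supremum. After reordering the unknowns, Cramer's rule shows that for $\sigma=(x,y)$, with $x$ valued in $\cc^\varrho$, the equation $f\sigma=0$ is equivalent to
$$\Delta x+\Gamma y=0 .$$
Here $\Delta$ and the entries of $\Gamma$ are normalized minors, up to sign. They have degree at most $\delta=md$, they are bounded by $1$ on $B$, and $\sup_B|\Delta|=1$. In particular the polynomials $s_i=(-\Gamma e_i,\Delta e_i)$, where $(e_i)$ is the canonical basis of $\cc^{m-\varrho}$, are bounded and satisfy $fs_i=0$.

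Write $z=(z',z_n)$. After a unitary change of variables, a nonzero polynomial has no zero on some circle $\{z'=0,\ |z_n|=t\}$ with $t\in[\frac14,\frac12]$. The set of possible $\Delta$ is compact. Hence there is $c_1\in(0,\frac12)$, depending only on $n$ and $\delta$, such that for suitable unitary coordinates and a suitable $t$,
$$|\Delta(z)|\geq c_1\qquad\text{when }|z'|<c_1\text{ and }|z_n|=t .$$
On $P=\{|z'|<c_1,\ |z_n|<t\}$, Cauchy's formula gives $y=\Delta Q+y'$ with
\begin{align*}
Q(z)&=\frac1{2i\pi}\int_{|\zeta|=t}\frac{y(z',\zeta)}{\Delta(z',\zeta)}\,\frac{d\zeta}{\zeta-z_n},\\
y'(z)&=\frac1{2i\pi}\int_{|\zeta|=t}\frac{y(z',\zeta)}{\Delta(z',\zeta)}\,\frac{\Delta(z',\zeta)-\Delta(z)}{\zeta-z_n}\,d\zeta .
\end{align*}
The map $Q$ is bounded for $|z_n|<t/2$, and $y'$ is a polynomial in $z_n$ of degree less than $\delta$ with bounded holomorphic coefficients. We have $\sigma-\sum Q_is_i=(x',y')$, where $x'$ is holomorphic on $P$ and $\Delta x'=-\Gamma y'$.

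Write $\Delta=WV$, where $W$ is the monic polynomial in $z_n$ whose roots are those of $\Delta(z',\cdot)$ in $|z_n|<t$. The coefficients of $W$ are holomorphic and bounded. By Euclidean division, $V$ is also a polynomial in $z_n$ with bounded holomorphic coefficients. Moreover $V$ has no zero in $P$, and $|W|\leq1$ on $|z_n|=t$, so $|V|\geq c_1$ on $P$ by the minimum principle.

Since $Vx'=-\Gamma y'/W$ is holomorphic on $P$, the Euclidean division of $\Gamma y'$ by $W$ has no remainder. Therefore $\tau=V\cdot(x',y')$ is a polynomial in $z_n$ of degree at most $2\delta$, with bounded holomorphic coefficients.

The equation $f\tau=0$ is a linear system for these $m(2\delta+1)$ coefficients, and its matrix is a polynomial of degree at most $d$ in $z'$. We apply the induction hypothesis to it on the ball $|z'|<c_1$. On a smaller ball we obtain a bounded holomorphic map $z'\mapsto\tilde\tau(z')$, whose values are polynomials $s$ in $n$ variables of bounded degree with $fs=0$, such that $\tilde\tau(z')(z)=\tau(z)$. We take
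$$\tilde\sigma(z)=\sum Q_i(z)s_i+V(z)^{-1}\tilde\tau(z').\qedhere$$
\end{proof}

\subsection{The $L^2$ case}
We prove Theorem \ref{convex}(i) in three steps.

\emph{First step: a resolution.} Let $E_0=\cc^m$ with its usual norm, and $f_0=f$. Suppose that $E_l$, its temperate norms and the polynomial $f_l$ have been defined. Let $E_{l+1}$ be the space $S$ which Lemma \ref{oka} associates with $f_l$; as a vector space it depends neither on the ball nor on the norms. For $s\in E_{l+1}$ we set
$$f_{l+1}(z)s=s(z)\in E_l,\qquad|s|_z=\sup_{\zeta\in B(z,1)}|s(\zeta)|_z .$$
Then $f_{l+1}$ is a polynomial, $f_lf_{l+1}=0$ and $|f_{l+1}(z)s|_z\leq|s|_z$.

These norms are temperate. Indeed, by Lemma \ref{geom}(i), $B(z,1)\subset B(a,1+2\|z-a\|_a)$. Since $s$ has degree at most $d'$, the maximum principle on the complex lines through $a$ gives $|s(\zeta)|_a\leq(1+2\|z-a\|_a)^{d'}|s|_a$ on $B(z,1)$. It remains to use (\ref{temp}) for $E_l$. We stop at $E_n$. All the dimensions, degrees and constants are bounded in terms of $n,m,d$.

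\emph{Second step: gluing the local solutions.} Let $c$ be a constant for which Lemma \ref{oka} holds for $f_0,\dots,f_{n-1}$, and let $\rho_l=\frac\kappa2(\frac c2)^l$. By Lemma \ref{geom}(i) we can choose $\varepsilon\in(0,\rho_n)$, depending only on $\rho_n$, so that
\begin{enumerate}[(a)]
\item $B(a,\rho_0)\subset B(z,\kappa)$ whenever $z\in B(a,\varepsilon)$;
\item $B(a,\rho_l/2)\subset B(b,\rho_l)$ for $l\leq n$ whenever $B(a,\varepsilon)$ meets $B(b,\varepsilon)$.
\end{enumerate}
Let $(\chi_a)_{a\in A}$ be an $\varepsilon$-partition. Since $N_g$ is finite almost everywhere, (a) and Montel's theorem show that (\ref{div}) has a holomorphic solution $c^0_a$ on $B(a,\rho_0)$ with least supremum $\nu_a$, and that
\begin{equation}\label{nu}
\nu(z):=\max\{\nu_a,\ a\in A,\ z\in B(a,\varepsilon)\}\leq N_g(z).
\end{equation}

For $1\leq l\leq n$ and for each tuple $(a_0,\dots,a_l)$ whose $\varepsilon$-balls have a common point, we construct a holomorphic map $c^l_{a_0\dots a_l}:B(a_0,\rho_l)\to E_l$ such that
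\begin{equation}\label{cech}
f_l\,c^l_{a_0\dots a_l}=\sum_{i=0}^l(-1)^ic^{l-1}_{a_0\dots\widehat{a_i}\dots a_l},\qquad|c^l_{a_0\dots a_l}|_{a_0}\lesssim\max_i\nu_{a_i}.
\end{equation}
Assume that $c^{l-1}$ is constructed. By (b), the alternating sum in (\ref{cech}) is defined on $B(a_0,\rho_{l-1}/2)$. It satisfies the stated bound there, because the norms at the points $a_i$ are comparable. It is annihilated by $f_{l-1}$: for $l=1$ because $fc^0_a=g$, and for $l\geq2$ because the square of the \v Cech differential is zero. Lemma \ref{oka}, applied on this ball with the norm $|\cdot|_{a_0}$, gives $c^l$. Here we use that, for polynomials of bounded degree, the suprema on this ball and on $B(a_0,1)$ are comparable.

We now define smooth $E_l$-valued $(0,l)$-forms on $D$ by
$$\gamma_l=\sum_{a_0,\dots,a_l}\chi_{a_0}\,\db\chi_{a_1}\wedge\dots\wedge\db\chi_{a_l}\;c^l_{a_0\dots a_l},\qquad0\leq l\leq n .$$
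Since $\sum\chi_a=1$ and $\sum\db\chi_a=0$, only the term $i=0$ of (\ref{cech}) contributes to $f_l\gamma_l$. Hence
$$f\gamma_0=g,\qquad f_l\gamma_l=\db\gamma_{l-1}\ \ (l\geq1),\qquad|\gamma_l|\lesssim\nu .$$

\emph{Third step: descent.} Set $\alpha_n=\gamma_n$, which is $\db$-closed for degree reasons. Suppose that $l\geq1$ and that $\alpha_l$ is a $\db$-closed $E_l$-valued $(0,l)$-form such that $f_l\alpha_l=f_l\gamma_l$ and $\int|\alpha_l|^2e^{-\varphi}\lesssim\int\nu^2e^{-\varphi}$. We solve $\db u_l=\alpha_l$ by Proposition \ref{flat} and put $\alpha_{l-1}=\gamma_{l-1}-f_lu_l$. Then
$$\db\alpha_{l-1}=f_l\gamma_l-f_l\alpha_l=0,\qquad f_{l-1}\alpha_{l-1}=f_{l-1}\gamma_{l-1},$$
and $\alpha_{l-1}$ satisfies the same kind of estimate. Finally $h=\alpha_0$ is holomorphic, $fh=g$ and
\begin{equation}\label{L2}
\int_D|h|^2e^{-\varphi}\lesssim\int_D\nu^2e^{-\varphi}.
\end{equation}
This step applies to every plurisubharmonic $\varphi$ for which the right-hand side is finite. With (\ref{nu}), it proves Theorem \ref{convex}(i).\qed

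\subsection{The $L^q$ case}
We prove Theorem \ref{convex}(ii). Assume that $N_g\in L^q(D)$ and $g\not\equiv0$. With $\nu_a$ as above and $k_a$ given by (\ref{ka}), we set
$$\lambda=\Big(\sum_{a\in A}\nu_a^q|k_a|\Big)^{1/q}.$$
Computing in the coordinates $w^a$, we find $\int_D|k_a|\lesssim\operatorname{vol}B(a,\varepsilon)$, and $|k_a|\gtrsim1$ on $B(a,\varepsilon)$. By (\ref{nu}) and the bounded overlap,
$$\nu\lesssim\lambda\qquad\text{and}\qquad\int_D\lambda^q\lesssim\int_DN_g^q .$$
By the mean value inequality the series converges locally uniformly, so $\log\lambda$ is plurisubharmonic. We apply (\ref{L2}) with $\varphi=(2-q)\log\lambda$ and get a solution $h$ such that
$$\int_D|h|^q\leq\int_D|h|^2\lambda^{q-2}+\int_D\lambda^q\lesssim\int_D\lambda^q\lesssim\int_DN_g^q .$$

Conversely, if $h$ is a holomorphic solution, the mean value inequality for $|h|^q$ gives
$$N_g(z)^q\lesssim\frac1{\operatorname{vol}B(z,1)}\int_{B(z,3\kappa/2)}|h|^q .$$
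For $\zeta\in B(z,\frac34)$, Lemma \ref{geom}(i) shows that $z\in B(\zeta,3)$ and that $\operatorname{vol}B(z,1)\eqsim\operatorname{vol}B(\zeta,1)$. Fubini's theorem then yields $\int_DN_g^q\lesssim\int_D|h|^q$.\qed

\medskip
The last argument only uses a solution on each ball $B(z,3\kappa/2)$. Given a finite open covering $(U_i)$ of $\overline D$, each of these balls lies in some $U_i$ when $\kappa$ is small. Thus $L^q$ solvability on each $D\cap U_i$ implies $N_g\in L^q(D)$, and hence $L^q$ solvability on $D$, as announced in the introduction.

\subsection{A pseudoconvex counterexample}
We prove Theorem \ref{counter}. Let $\eta=\frac1{20}$ and
$$\Sigma=\{s\in\cc,\ \re s>1,\ |\operatorname{Im}s|<1\},\qquad\Pi=\Sigma\times\{u\in\cc^3,\ \max|u_i|<\eta/4\}.$$
On $\Sigma$ we have $|\sin s|\leq\cosh1<2$, and $s^2=x^2+O(x)$ with $x=\re s$. Hence the map
$$\Theta(s,u)=\Big((1+u_1)e^{-s^2(2+\sin s)},\ (1+u_2)e^{-s^2(2-\sin s)},\ \sin s+u_3,\ e^{-s}\Big)$$
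is bounded on $\Pi$. It is injective, so $D=\Theta(\Pi)$ is a bounded pseudoconvex domain, on which $z_1$ and $z_2$ do not vanish. The map $h\mapsto\hat h=(h\circ\Theta)\det\Theta'$ is a bijection from $\oo(D)$ onto $\oo(\Pi)$ which preserves $L^2$ norms. We define $g$ by $\hat g=e^{-(2+\eta)s^2}$, and we set
$$U_1=\{\re z_3<\eta/4\},\qquad U_2=\{\re z_3>-\eta/4\}.$$

On $\Theta^{-1}(U_1)$ we have $\re\sin s<\eta/2$, so that
$$\big|\widehat{g/z_1}\big|=\frac{|e^{s^2(\sin s-\eta)}|}{|1+u_1|}\leq e^{-\eta x^2/2+O(x)}.$$
The same bound holds for $\widehat{g/z_2}$ on $\Theta^{-1}(U_2)$, which proves (i). For (ii), we take a smooth function $\chi$ of $\re z_3$, equal to $1$ for $\re z_3\leq-\eta/8$ and to $0$ for $\re z_3\geq\eta/8$, and we set $\gamma_1=\chi g/z_1$ and $\gamma_2=(1-\chi)g/z_2$.

Suppose that $g=z_1h_1+z_2h_2$ with $h_1,h_2$ holomorphic and in $L^2(D)$. By the mean value inequality, the functions $a_l(s)=\hat h_l(s,0)$ are bounded on $\{\re s\geq2,\ |\operatorname{Im}s|\leq\frac12\}$. They satisfy
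\begin{equation}\label{last}
a_1e^{-s^2\sin s}+a_2e^{s^2\sin s}=e^{-\eta s^2}.
\end{equation}
Let $s_0$ be a large multiple of $2\pi$ and consider the circle $s=s_0+\frac12e^{i\theta}$. On the quarter circle $|\theta-\pi|\leq\frac\pi4$ we have $\re\sin s\leq-\frac14$, so (\ref{last}) gives $\log|a_1|\leq-s_0^2/4+O(s_0)$ there. As $a_1$ is bounded on the rest of the circle, subharmonicity yields
$$\log|a_1(s_0)|\leq-s_0^2/16+O(s_0).$$
The opposite quarter circle gives the same bound for $a_2$. But (\ref{last}) at $s_0$ reads $a_1(s_0)+a_2(s_0)=e^{-s_0^2/20}$. This is impossible for large $s_0$, which proves (iii).\qed

\end{document}
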